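\documentclass[12pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newcommand{\Id}{\mathbf{1}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eq}{\mathsf{E}}
\newcommand{\Ea}{\overline{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\ev}{\mathbf{e}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\newenvironment{proofOF}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

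\title{Superdiffusivity of the two-dimensional KPZ equation with flat initial conditions and arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \sloppy

\begin{abstract}
We consider the KPZ equation in $2+1$ dimensions with spatially smooth noise, flat initial conditions and nonlinearity $\nabla h\cdot Q\nabla h$. We prove that it is superdiffusive for every symmetric matrix $Q\neq 0$, of any size and signature. In the large time limit, the width of the response function at time lag $u$, measured by any moment of order $p>4$, exceeds $\sqrt u$ by a power of $\log u$, apart from a set of lags of zero logarithmic density. The proof needs neither an invariant measure nor the Cole-Hopf transformation. It rests on the maximum principle, Galilean invariance and a quantitative mean ergodic theorem in $L^1$.
\end{abstract}

\section{Introduction}
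The Kardar-Parisi-Zhang (KPZ) equation~\cite{KPZ86},
\begin{equation}\label{eqIntro}
\partial_t h=\tfrac12\Delta h+\tfrac12\nabla h\cdot Q\nabla h+\textrm{noise},
\end{equation}
describes the height of a surface growing randomly over a $d$-dimensional substrate. The symmetric matrix $Q$ stands for the Hessian of the growth speed as a function of the slope. For $Q=0$ the equation is linear, and a local disturbance spreads over a distance $\sqrt u$ in time $u$. The first question about (\ref{eqIntro}) is whether the nonlinearity changes this.

For $d=1$ it does, and solvable models give a detailed answer. Following Sasamoto~\cite{Sas05}, Borodin, Ferrari and Pr\"ahofer~\cite{BFP07} analyzed growth on a flat substrate through the discrete time TASEP with periodic initial configurations. For a discrete family of slopes they found correlations on the scale $t^{2/3}$ and the same limit, the Airy$_1$ process. General initial data are treated in~\cite{MQR21,ACH24}.

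A physical surface has $d=2$. This is the critical dimension, since for $d\geq3$ a weak nonlinearity can leave the behavior diffusive, see e.g.~\cite{CY06}. Wolf~\cite{Wol91} predicted two classes. For $\det Q>0$ (isotropic class) new power laws should appear. For $\det Q\leq0$ (anisotropic class) the exponents should be those of the linear equation, and logarithmic fluctuations were indeed found in solvable models~\cite{PS97,BF14}. The rigorous literature on (\ref{eqIntro}) with $d=2$ falls into three groups.

In the first group the coupling is sent to zero with the scale of observation~\cite{CSZ20,CET23b}; see~\cite{Crit26,Asym26} for recent work on the critical window. In the second the coupling is fixed and the invariant measure is explicit. Here the closest result to ours is that of Cannizzaro, Erhard and Toninelli~\cite{CET23}. They take $Q$ proportional to $\mathrm{diag}(1,-1)$ and cut off the nonlinearity in such a way that the Gaussian free field stays invariant. For the stationary process they prove that the diffusivity grows like $\sqrt{\log t}$, up to powers of $\log\log t$ and in the sense of Laplace transforms. As they point out, up to rotations no other $Q$ has a Gaussian stationary state. Their resolvent method goes back to~\cite{LQSY04,Yau04}. It has recently produced scaling limits for related models~\cite{CKM26,Mou26}, again from an explicit invariant measure. In the third group $Q$ is a multiple of the identity, so that the Cole-Hopf transformation leads to a directed polymer. Polymers in $d=2$ are in strong disorder at every coupling~\cite{CH02,Lac10}, but this does not by itself bound their displacement from below.

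In this paper we treat all $Q\neq0$ at once, at fixed coupling and from flat initial conditions. We regularize only the noise. For indefinite $Q$ the problem then has no known invariant measure, no linearizing transformation and no convexity. The observable is the response of the height to the noise which acted a time $u$ earlier. It is a probability density in space. Let $\sigma(u)$ be its width, measured by a moment of order $p>4$. In Theorem~\ref{ThmMain} and Corollary~\ref{CorMain} we prove that, in the large time limit,
\begin{equation}\label{eqIntroResult}
\lim_{u\to\infty}\frac{\sigma(u)}{\sqrt u}=\infty,\qquad\textrm{and}\qquad\sigma(u)\geq\sqrt u\,(\log u)^{\delta}
\end{equation}
for all $u$ outside a set of zero logarithmic density. The exponent $\delta>0$ depends only on $p$. Thus no quadratic nonlinearity leaves two-dimensional growth diffusive.

The result is a lower bound and it is not sharp. Our $\delta$ is very small, while~\cite{CET23} suggests $\delta=1/4$ for $\det Q<0$ and a power of $u$ is expected for $\det Q>0$. We do not reach the second moment, which defines the usual bulk diffusivity, and we do not identify a scaling limit.

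\vspace{1em} \emph{Reformulation of the result}. The response function is the law of a diffusion which runs backwards in time with drift $Q\nabla h$. We call it the backward characteristic. If $Q$ is a multiple of the identity, it is the Brownian directed polymer. If $Q=\mathrm{diag}(1,-1)$, then $h$ is formally the value of a zero-sum game in a random potential, where each of two players steers one coordinate, and the characteristic is the trajectory of optimal play. By (\ref{eqIntroResult}) all these paths are superdiffusive. The use of this diffusion for non-convex Hamilton-Jacobi equations is the adjoint method of Evans~\cite{Eva10}.

\vspace{1em} \emph{New features}. Start characteristics from all points and let $\psi_u$ be their density after a time $u$, conditioned on the earlier noise. The map $u\mapsto\psi_u$ is an orbit of a Markov semigroup. Suppose that $\sigma(u)$ is of order $\sqrt u$ on some scale. Galilean invariance then has two consequences. First, $\psi_u$ is uniformly integrable. Second, $\psi_u$ is correlated with the curvature of the surface on the scale $\sqrt u$, because curvature focuses characteristics. In dimension two the size of this correlation does not depend on $u$. So the orbit moves by a fixed amount on each diffusive scale, while it stays uniformly integrable. By the mean ergodic theorem of Kakutani and Yosida~\cite{Kre85}, this cannot go on forever.

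To get a rate we prove a quantitative form of that theorem, Proposition~\ref{PropErgodic}. Bounds on the number of fluctuations of ergodic averages are known in uniformly convex spaces~\cite{AR15}, but here the operators are contractions only on $L^1$. The use of Galilean invariance is classical for Burgers turbulence and polymers, see e.g.~\cite{BK18}. Our proof of uniform integrability is related to the idea of bounding height fluctuations by transversal fluctuations, as in Chatterjee's proof of the KPZ relation~\cite{Cha13}.

\vspace{1em} \emph{Outline}. Section~\ref{SectModelResult} contains the definitions and the main result. In Section~\ref{SectDensity} we derive the Galilean identity and construct the Markov semigroup. The ergodic estimate is proven in Section~\ref{SectErgodic} and the main result in Section~\ref{SectAsympt}. Appendix~\ref{AppSolutions} deals with existence and differentiability of the solution, and Appendix~\ref{AppDrift} with a moment bound for the drift.

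\section{Model and results}\label{SectModelResult}
We work on the torus $\T=(\R/N\Z)^2$, $N\geq4$, with bounds which are uniform in $N$. Functions on $\T$ are regarded as periodic functions on $\R^2$. For $x\in\T$, $|x|$ is the distance to the origin. Let $\xi$ be a white noise on $\R_+\times\T$. We write $\xi(f)=\int f\,\dx\xi$, and $\F_s$ for the $\sigma$-field generated by the noise up to time $s$. Fix a smooth even probability density $\rho$ supported in the unit disc, and a real symmetric $2\times2$ matrix $Q$. The height function is the solution of
\begin{equation}\label{eqKPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12\nabla h\cdot Q\nabla h+\rho*\xi,\qquad h(0,\cdot)=0,
\end{equation}
where the convolution is in space. Any other noise strength can be absorbed into $Q$ by rescaling $h$. The solution exists for all times and is smooth in space, see Appendix~\ref{AppSolutions}. We set $h=0$ at negative times, and $b=Q\nabla h$.

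\begin{defin}[Backward characteristic]
Let $B$ be a planar Brownian motion independent of $\xi$. The \emph{backward characteristic} from $(t,x)$ is the solution in $\R^2$ of
\begin{equation}
\dx X^{t,x}_r=b(t-r,X^{t,x}_r)\,\dx r+\dx B_r,\qquad X^{t,x}_0=x.
\end{equation}
\end{defin}
We denote by $\Eq$ the expectation at fixed $\xi$, and by $\E$ the full expectation. As shown in Lemma~\ref{LemResponse}, the response function is
\begin{equation}
\E\big[h(t,0)\,\xi(t-r,y)\big]=\E\,\rho(X^{t,0}_r-y),\qquad 0<r<t.
\end{equation}
We observe the surface during a time interval $[0,S]$. For $p>4$, the width of the response up to lag $u$ is
\begin{equation}\label{eqSigma}
\sigma(u)=\sigma(u;S,N)=\sup_{0\leq r\leq u}\Big(\frac1S\int_0^S\E|X^{t,0}_r|^p\,\dx t\Big)^{1/p}.
\end{equation}
For $Q=0$ this is a constant times $\sqrt u$. For $Q\neq0$ such a bound can hold only on a limited number of scales.

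\begin{thm}\label{ThmMain}
Let $Q\neq0$ and $p>4$. There are constants $\kappa=\kappa(p)$ and $C=C(p,Q,\rho)$ such that, for all $N\geq4$, $S\geq1$ and $A\geq1+\sigma(1)^2$,
\begin{equation}\label{eqMain}
\int_1^{\min\{S,N^2\}}\Id\big(\sigma(u)^2\leq Au\big)\,\frac{\dx u}{u}\leq CA^{\kappa}.
\end{equation}
\end{thm}

\noindent {\bf Large time limit}. Take any sequences $S_n\to\infty$ and $N_n\to\infty$, and set
\begin{equation}
\sigma_\infty(u)=\limsup_{n\to\infty}\sigma(u;S_n,N_n)\in[0,\infty].
\end{equation}

\begin{cor}\label{CorMain}
Let $Q\neq0$ and $p>4$. Then $\sigma_\infty(u)/\sqrt u\to\infty$ as $u\to\infty$. Moreover, for $0<\delta<1/(2\kappa)$,
\begin{equation}
\lim_{U\to\infty}\frac1{\log U}\int_1^U\Id\big(\sigma_\infty(u)<\sqrt u\,(\log u)^\delta\big)\,\frac{\dx u}{u}=0.
\end{equation}
\end{cor}
\begin{proof}
The function $\sigma_\infty$ is non-decreasing, so we may assume $\sigma_\infty(1)<\infty$. Let $E_A=\{u\geq1:\sigma_\infty(u)^2<Au\}$. For $A>1+\sigma_\infty(1)^2$, Fatou's lemma and (\ref{eqMain}) give $\int_{E_A}\dx u/u\leq CA^\kappa$. If $u\geq2$ is in $E_A$, then $[u/2,u]\subset E_{2A}$. Hence $E_A$ is bounded, which is the first claim. For the second take $A=(\log U)^{2\delta}$.
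\end{proof}

\begin{rem}{\rm
One expects $\sigma_\infty$ to be finite. We do not prove this, and the lower bounds do not depend on it. The result holds for all slopes: if $h(t,x)=\alpha\cdot x$ for $t\leq 0$, the change of variables in the proof of Lemma~\ref{LemGalilei} shows that the law of $X^{t,0}_r-rQ\alpha$ does not depend on $\alpha$.}
\end{rem}

\section{Density of characteristics}\label{SectDensity}
Let $D$ denote the Malliavin derivative with respect to $\xi$. The following lemma is proven in Appendix~\ref{AppSolutions}.

\begin{lem}\label{LemResponse}
The variable $F=h(t,x)$ belongs to $\mathbb{D}^{1,2}$, and
\begin{equation}\label{eqMalliavin}
D_{s,y}F=\Id(0<s<t)\,\Eq\,\rho(X^{t,x}_{t-s}-y),\qquad y\in\T.
\end{equation}
\end{lem}

We use three standard identities for $F\in\mathbb{D}^{1,2}$, see~\cite[Chapter 1]{Nua06}. The first is integration by parts,
\begin{equation}\label{eqIBP}
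\E[\xi(f)F]=\E\int f(z)\,D_zF\,\dx z.
\end{equation}
The second follows from the Clark-Ocone formula,
\begin{equation}\label{eqClark}
\mathrm{Var}\big(\E[F|\F_{s_0}]\big)=\int_0^{s_0}\dx s\int_\T\dx y\,\E\Big[\big(\E[D_{s,y}F|\F_s]\big)^2\Big].
\end{equation}
The third is the symmetry of the second Wiener chaos. For a square integrable function $\Phi$ of two space-time points,
\begin{equation}\label{eqSym}
\int\E\big[\xi(\Phi(\cdot,z))\,D_zF\big]\dx z=\int\E\big[\xi(\Phi(z,\cdot))\,D_zF\big]\dx z.
\end{equation}
Indeed, for $\Phi=f_1\otimes f_2$ both sides equal $\E[F(\xi(f_1)\xi(f_2)-\int f_1f_2)]$, and both sides are continuous in $\Phi\in L^2$.

The next identity is the form in which we use Galilean invariance.

\begin{lem}\label{LemGalilei}
For $0\leq s<t$,
\begin{equation}\label{eqGalilei}
(t-s)\,Q\nabla_x\E[h(t,x)|\F_s]=\E\big[X^{t,x}_{t-s}-x\,\big|\,\F_s\big].
\end{equation}
\end{lem}
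\begin{proof}
For $\alpha\in\R^2$ let $H^\alpha$ solve (\ref{eqKPZ}) on $[s,t]$ with $\nabla h$ replaced by $\nabla H^\alpha+\alpha$ in the nonlinearity, and with $H^\alpha(s,\cdot)=h(s,\cdot)$. Then
\begin{equation}\label{eqShear}
(r,x)\mapsto H^\alpha\big(r,x-(r-s)Q\alpha\big)-\tfrac12(r-s)\,\alpha\cdot Q\alpha
\end{equation}
solves the original equation with the noise $\xi(r,x-(r-s)Q\alpha)$. For $r>s$ this is again a white noise independent of $\F_s$. Therefore
\begin{equation}
\E[H^\alpha(t,x)|\F_s]=\E\big[h(t,x+(t-s)Q\alpha)\big|\F_s\big]+\tfrac12(t-s)\,\alpha\cdot Q\alpha.
\end{equation}
We differentiate at $\alpha=0$, which is justified in Appendix~\ref{AppSolutions}. The derivative $w=\nabla_\alpha H^\alpha|_{\alpha=0}$ solves $\partial_rw=\frac12\Delta w+b\cdot\nabla w+b$ and vanishes at time $s$. Thus
\begin{equation}
w(t,x)=\Eq\int_0^{t-s}b(t-r,X^{t,x}_r)\,\dx r=\Eq\big[X^{t,x}_{t-s}-x\big],
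\end{equation}
and (\ref{eqGalilei}) follows.
\end{proof}

For $s<t$ let $G(t,x;s,\cdot)$ be the density on $\T$ of $X^{t,x}_{t-s}$ at fixed $\xi$. It is $\F_t$-measurable. The \emph{density of characteristics} is
\begin{equation}
\psi(s,t;y)=\E\Big[\int_\T G(t,x;s,y)\,\dx x\,\Big|\,\F_s\Big],\qquad\psi(s,t)=\psi(s,t;0).
\end{equation}
It is stationary in $y$ and has mean one.

Since the process is not stationary in time, we make time part of the state. Let $\mu=S^{-1}\dx s\otimes\Pb$, a measure on the progressive $\sigma$-field of $\R\times\Omega$. Thus $L^1(\mu)$ consists of adapted processes $f(s)$, $s\in\R$. Write $f(s;x)$ for $f(s)$ evaluated at the noise $\xi(\cdot,\cdot+x)$, and define
\begin{equation}
(\PP_rf)(s)=\E\Big[\int_\T f(s+r;x)\,G(s+r,x;s,0)\,\dx x\,\Big|\,\F_s\Big],\qquad r>0.
\end{equation}

\begin{lem}\label{LemMarkov}
The $\PP_r$ form a semigroup of positive operators on $L^1(\mu)$ which preserve the integral. For $y_0(s)=\Id(0\leq s\leq S)$ we have
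\begin{equation}\label{eqOrbit}
(\PP_ry_0)(s)=\Id(0\leq s+r\leq S)\,\psi(s,s+r),
\end{equation}
and $\PP_ry_0\to y_0$ in $L^1(\mu)$ as $r\to0$. For adapted $V$, non-negative or integrable,
\begin{equation}\label{eqDuality}
\int V\,\PP_ry_0\,\dx\mu=\frac1S\int_0^S\E\,V(t-r;X^{t,0}_r)\,\dx t.
\end{equation}
\end{lem}
\begin{proof}
Positivity and (\ref{eqOrbit}) are clear. The semigroup property follows from the Chapman-Kolmogorov equation, because $G(s+r,\cdot\,;s,\cdot)$ is $\F_{s+r}$-measurable. By translation invariance of the noise,
\begin{equation}
\E\int_\T f(s+r;x)G(s+r,x;s,0)\,\dx x=\E\Big[f(s+r)\int_\T G(s+r,0;s,-x)\,\dx x\Big],
\end{equation}
and the last integral equals one. The same shift gives (\ref{eqDuality}). Finally, $\int_\T G(s+r,x;s,0)\dx x$ has mean one, and its logarithm is at most $r\sup_{[s,s+r]\times\T}|\mathrm{div}\,b|$ in absolute value. By Scheff\'e's lemma it tends to one in $L^1(\Pb)$ as $r\to 0$.
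\end{proof}

\section{Ergodic averages}\label{SectErgodic}
In this section $\mu$ is any $\sigma$-finite measure and $(\PP_r)_{r>0}$ is any semigroup of positive operators on $L^1(\mu)$ which preserve the integral. Let $y_0$ be a probability density with $\PP_ry_0\to y_0$ as $r\to0$. Given $K\geq2$ and times $\tau_1,\ldots,\tau_J>0$ with $\tau_{j+1}\geq K\tau_j$, define the iterated Abel means
\begin{equation}\label{eqAbel}
y_j=\frac1{\tau_j}\int_0^\infty e^{-r/\tau_j}\,\PP_ry_{j-1}\,\dx r=\int_0^\infty k_j(r)\,\PP_ry_0\,\dx r.
\end{equation}
Here $k_j$ is the density of a sum of independent exponential variables with means $\tau_1,\ldots,\tau_j$. Since $\prod_{i<j}(1-\tau_i/\tau_j)^{-1}\leq\prod_{n\geq1}(1-2^{-n})^{-1}<4$, we have
\begin{equation}\label{eqk}
k_j(r)\leq\frac4{\tau_j}e^{-r/\tau_j},\qquad\tau_j\leq\int_0^\infty r\,k_j(r)\,\dx r\leq2\tau_j.
\end{equation}
Let $\mathrm{Hel}(y,y')=\|\sqrt y-\sqrt{y'}\|_{L^2(\mu)}$ be the Hellinger distance.

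\begin{prop}\label{PropErgodic}
With $y^*=\max_{0\leq j\leq J}y_j$,
\begin{equation}\label{eqErgodic}
\sum_{j=1}^J\mathrm{Hel}(y_j,y_{j-1})^2\leq4\big(3+\log(J+1)\big)\int y^*\dx\mu+\frac{4\pi J}{\sqrt K}.
\end{equation}
\end{prop}
\begin{proof}
The idea is to measure the entropy of $y_j$ relative to the sum of the slower averages, which is almost invariant on the time scale $\tau_j$. We omit $\dx\mu$ from the integrals. Set $W_j=\sum_{i=j}^Jy_i$ and $W_{J+1}=0$, and write $\LL f=\lim_{r\to0}(\PP_rf-f)/r$ when the limit exists in $L^1$. By (\ref{eqAbel}), for $j\geq 1$,
\begin{equation}\label{eqResolvent}
\LL y_j=\frac{y_j-y_{j-1}}{\tau_j},\qquad\tau_j\|\LL W_{j+1}\|_1\leq\sum_{i>j}\frac{2\tau_j}{\tau_i}\leq\frac4K.
\end{equation}
For any $f\in L^1$ we have $\int_{\{f>0\}}(\PP_rf-f)\leq\int\PP_rf_+-\int f_+=0$. This gives Kato's inequality $\int_{\{f>0\}}\LL f\leq0$. We apply it to $f=y_j-\theta W_{j+1}$, $\theta>0$. Using (\ref{eqResolvent}) and $\int y_j=\int y_{j-1}=1$ we get
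\begin{equation}\label{eqKato}
\int_{\{y_j\leq\theta W_{j+1}\}}y_{j-1}\leq\int_{\{y_j\leq\theta W_{j+1}\}}y_j+\min\{1,4\theta/K\}.
\end{equation}

For $0\leq j\leq J$ define
\begin{equation}
\Lambda_j=\int_0^\infty\Id(y_j\leq\theta W_{j+1})\frac{\dx\theta}{\theta(1+\theta)},\qquad H_j=\int y_j\Lambda_j,
\end{equation}
with the convention $0\cdot\infty=0$. Then $\Lambda_j=\log(W_j/y_j)$ where $y_j>0$, and $\Lambda_j=\infty$ elsewhere. Moreover $0\leq H_j\leq\int W_{j+1}<\infty$ and $H_J=0$. We integrate (\ref{eqKato}) against $\dx\theta/(\theta(1+\theta))$ and use $\min\{1,x\}\leq\sqrt x$. The result is
\begin{equation}\label{eqEntropy}
\int y_{j-1}\Lambda_j\leq H_j+\frac{2\pi}{\sqrt K}.
\end{equation}
In particular $y_j>0$ almost everywhere on $\{y_{j-1}>0\}$.

Let $z_j=y_{j-1}y_j/W_j$, with $z_j=0$ where $W_j=0$. On $\{y_{j-1}>0\}$ we have $\Lambda_j-\Lambda_{j-1}=\log\big(y_{j-1}/(y_j+z_j)\big)$. We subtract $H_{j-1}$ from (\ref{eqEntropy}) and use the inequality $a\log(a/c)\geq(\sqrt a-\sqrt c)^2+a-c$. This gives
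\begin{equation}
\mathrm{Hel}(y_{j-1},y_j+z_j)^2\leq H_j-H_{j-1}+\frac{2\pi}{\sqrt K}+\int z_j.
\end{equation}
Also $\mathrm{Hel}(y_j+z_j,y_j)^2\leq\int z_j$. By the triangle inequality, and since $H_J-H_0\leq0$,
\begin{equation}
\sum_{j=1}^J\mathrm{Hel}(y_j,y_{j-1})^2\leq\frac{4\pi J}{\sqrt K}+4\int\sum_{j=1}^Jz_j.
\end{equation}

It remains to bound $\sum_jz_j$ at a point where $y^*>0$. Let $i$ be the largest index with $W_i\geq y^*$. For $j<i$ we have $z_j\leq y^*y_j/W_j\leq y^*\log(W_j/W_{j+1})$. These terms add up to at most $y^*\log(W_0/W_i)\leq y^*\log(J+1)$. For the other terms we use $z_j\leq y_{j-1}$. Those with $j=i$ and $j=i+1$ are at most $y^*$ each, and those with $j\geq i+2$ add up to at most $W_{i+1}<y^*$.
\end{proof}

\section{Asymptotic analysis}\label{SectAsympt}
\subsubsection*{Proof of Theorem~\ref{ThmMain}}
From now on $\ev$ is a unit vector with $Q\ev=\lambda\ev$ and $\lambda\neq0$. The constants $C$, and those in $\Or(\cdot)$, depend only on $p$, $Q$ and $\rho$. The left side of (\ref{eqMain}) increases with $A$, so we may and do assume that $A$ is larger than such a constant. Recall that $\sigma(1)^2\leq A$. We call a lag $u\geq1$ \emph{diffusive} if $\sigma(u)^2\leq Au$.

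To apply Proposition~\ref{PropErgodic} we need an upper bound on its right side and a lower bound on its left side. They are given in Propositions~\ref{PropUI} and~\ref{PropBias}. For a random function $f(s,t)$ we write
\begin{equation}
\langle f\rangle_u=\frac1{Su}\iint\Id(0\leq s<t\leq S,\ t-s\leq u)\,\E f(s,t)\,\dx s\,\dx t.
\end{equation}
This is an integral against a measure of mass at most one.

\begin{prop}[Uniform integrability]\label{PropUI}
There is a $\kappa_1=\kappa_1(p)\geq10$ such that for every diffusive $u\leq N^2A^{-\kappa_1}$,
\begin{equation}
\big\langle(\psi-A^{\kappa_1})_+\big\rangle_u\leq A^{-34}.
\end{equation}
\end{prop}

Next, let $u_1,\ldots,u_J$ be diffusive lags such that
\begin{equation}\label{eqScales}
A\leq u_j\leq\min\{S/2,N^2A^{-\kappa_1}\},\qquad u_{j+1}\geq A^{66}u_j.
\end{equation}
Define $y_j$ by (\ref{eqAbel}), with $\PP_r$ and $y_0$ as in Lemma~\ref{LemMarkov}, $\tau_j=u_j/A$ and $K=A^{66}$. By (\ref{eqk}), lags beyond $u_j/2$ hardly contribute:
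\begin{equation}\label{eqTrunc}
\tilde y_j=\int_0^{u_j/2}k_j(r)\,\PP_ry_0\,\dx r\qquad\textrm{satisfies}\qquad\|y_j-\tilde y_j\|_1\leq4e^{-A/2}.
\end{equation}

\begin{prop}[Focusing on each scale]\label{PropBias}
For $2\leq j\leq J$,
\begin{equation}
\mathrm{Hel}(y_j,y_{j-1})\geq A^{-16}.
\end{equation}
\end{prop}

\begin{proofOF}{Theorem~\ref{ThmMain}}
Let $J=\lceil A^{\kappa_1+33}\rceil$ and suppose that there are $J$ diffusive lags as in (\ref{eqScales}). We estimate $\int y^*\dx\mu$. All $y_j$ vanish for $s>S$. By (\ref{eqOrbit}) and (\ref{eqk}), the mass of $y_j$ on $\{s<0\}$ is at most $2\tau_j/S$, and these masses add up to at most $4$. By Jensen's inequality, the bound $k_j\leq4A/u_j$, (\ref{eqTrunc}) and Proposition~\ref{PropUI},
\begin{equation}
\int_{\{s\geq0\}}(y_j-A^{\kappa_1})_+\,\dx\mu\leq4A\big\langle(\psi-A^{\kappa_1})_+\big\rangle_{u_j}+4e^{-A/2}\leq5A^{-33}.
\end{equation}
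The set $\{0\leq s\leq S\}$ has $\mu$-measure one. Hence
\begin{equation}
\int y^*\dx\mu\leq A^{\kappa_1}+5JA^{-33}+4\leq CJA^{-33}.
\end{equation}
Propositions~\ref{PropErgodic} and~\ref{PropBias} now give
\begin{equation}
(J-1)A^{-32}\leq CJA^{-33}\log A,
\end{equation}
which is false for large $A$.

So there is no such sequence. Consequently the diffusive lags in the range allowed by (\ref{eqScales}) have measure at most $66J\log A$ with respect to $\dx u/u$. The rest of $[1,\min\{S,N^2\}]$ has measure at most $C\log A$. This proves (\ref{eqMain}) with $\kappa=\kappa_1+34$.
\end{proofOF}

\subsubsection*{Proof of the uniform integrability}
We first treat the mollified density $\bar\psi(s,t;\cdot)=\rho*\psi(s,t;\cdot)$, and write $\bar\psi(s,t)=\bar\psi(s,t;0)$.

\begin{lem}\label{LemUI}
Let $u$ be diffusive and $\eta\in(0,1)$. Assume that $\ell=4\sqrt{Au/\eta}$ is at most $N/4$. Then
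\begin{equation}
\big\langle(\bar\psi-M(\eta))_+\big\rangle_u\leq4\eta,\qquad\textrm{where}\quad M(\eta)=256\lambda^{-2}A^3\eta^{-5}.
\end{equation}
\end{lem}

To remove the mollifier we need a bound on the drift, which is proven in Appendix~\ref{AppDrift}. We fix $q=(p+4)/2$, so that $4<q<p$.

\begin{lem}\label{LemDrift}
We have $\big(S^{-1}\int_0^S\E|b(t,0)|^q\,\dx t\big)^{1/q}\leq CA$.
\end{lem}

\begin{proofOF}{Lemma~\ref{LemUI}}
Let $m(t,x;s,y)=\E[D_{s,y}h(t,x)|\F_s]\geq0$. By (\ref{eqMalliavin}),
\begin{equation}
\bar\psi(s,t)=\int_\T m(t,x;s,0)\,\dx x,\qquad0<s<t.
\end{equation}
For $t\geq\eta u$ set $\bar h(x)=\E[h(t,x)|\F_{t-\eta u}]$. Taking the scalar product of (\ref{eqGalilei}) with $\ev$, we see that $\E|\ev\cdot\nabla\bar h(x)|^2\leq(\lambda\eta u)^{-2}\,\E|X^{t,0}_{\eta u}|^2$ for every $x$. We integrate along the segment from $0$ to $\ell\ev$ and apply (\ref{eqClark}) to $F=h(t,0)-h(t,\ell\ev)$. This gives
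\begin{equation}\label{eqL2}
\int_0^{t-\eta u}\dx s\int_\T\dx y\,\E\big[\big(m(t,0;s,y)-m(t,\ell\ev;s,y)\big)^2\big]\leq\frac{\ell^2\,\E|X^{t,0}_{\eta u}|^2}{(\lambda\eta u)^2}.
\end{equation}
The two densities in (\ref{eqL2}) are concentrated in different places, so this is an $L^2$ bound on most of each. To make this precise, define
\begin{equation}
\psi_1(s,t)=\Id(t-s\geq\eta u)\int_{|x|\leq\ell/2}\big(m(t,x;s,0)-m(t,x+\ell\ev;s,0)\big)_+\dx x.
\end{equation}
By the Cauchy-Schwarz inequality, translation invariance and (\ref{eqL2}),
\begin{equation}
\langle\psi_1^2\rangle_u\leq\frac{\ell^4\sigma(u)^2}{\lambda^2\eta^2u^3}\leq\eta M(\eta).
\end{equation}
For $t-s\geq\eta u$ we have
\begin{equation}
0\leq\bar\psi(s,t)-\psi_1(s,t)\leq2\int_{|x|\geq\ell/2}m(t,x;s,0)\,\dx x.
\end{equation}
Since $\ell\geq4$, the mean of the right side is at most $2\,\Pb(|X^{t,0}_{t-s}|\geq\ell/4)$. The lags below $\eta u$ contribute at most $\eta$ to $\langle\bar\psi\rangle_u$. Hence
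\begin{equation}
\langle\bar\psi-\psi_1\rangle_u\leq\eta+32\sigma(u)^2/\ell^2\leq3\eta.
\end{equation}
The claim follows from $(\bar\psi-M)_+\leq(\bar\psi-\psi_1)+\psi_1^2/M$.
\end{proofOF}

\begin{proofOF}{Proposition~\ref{PropUI}}
Over a short time $\e\in(0,1)$ we compare the characteristic with a Brownian motion. Let $\gamma_r$ be the density of $B_r$ on $\R^2$ and $\gamma^\T_r$ its periodization. For $t-s>\e$ the semigroup property gives $\psi(s,t)\leq\E[\psi'+\psi''|\F_s]$, where
\begin{align}
\psi'&=\int_\T\psi(s+\e,t;x)\,\gamma^\T_\e(x)\,\dx x,\\
\psi''&=\int_\T\psi(s+\e,t;x)\,\big(G(s+\e,x;s,0)-\gamma^\T_\e(x)\big)_+\dx x.
\end{align}

Let $\nu(x)=e^{-|x|}/(2\pi)$, a probability density on $\R^2$. We have $\gamma_\e\leq C_0\e^{-1}\nu*\rho$ for an absolute constant $C_0$. So $\psi'$ is at most $C_0\e^{-1}$ times an average of translates of $\bar\psi(s+\e,t)$. By Jensen's inequality, for any $M>0$,
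\begin{equation}\label{eqPsi1}
\E\big(\psi'-C_0\e^{-1}M\big)_+\leq C_0\e^{-1}\,\E\big(\bar\psi(s+\e,t)-M\big)_+.
\end{equation}

To bound $\psi''$, set
\begin{equation}
I(x)=\int_0^\e\dx r\int_{\R^2}\gamma_r(y-x)\,|b(s+\e-r,y)|^2\dx y,\qquad I^*=\sup_{|x|\leq1}I(x).
\end{equation}
Fix $\xi$. By Girsanov's theorem, $I(x)/2$ is the relative entropy of $x+B$ with respect to $X^{s+\e,x}$ on the time interval $[0,\e]$. By Pinsker's inequality their total variation distance is at most $\min\{1,\sqrt{I(x)}\}$. We use translation invariance, first as in Lemma~\ref{LemMarkov} and then to average over the position with weight $\rho$. This gives, for any $M>0$,
\begin{align}\label{eqPsi2}
\E\psi''&\leq\E\big[\psi(s+\e,t)\min\{1,\sqrt{I(0)}\}\big]\leq\E\big[\bar\psi(s+\e,t)\min\{1,\sqrt{I^*}\}\big]\nonumber\\
&\leq\E\big(\bar\psi(s+\e,t)-M\big)_++M\,\E\sqrt{I^*}.
\end{align}
The exponent conjugate to $q/2$ is $q'=q/(q-2)<2$. For $|x|\leq 1$ and $r\leq1$ we have $\int\gamma_r(y-x)^{q'}e^{(q'-1)|y|}\dx y\leq Cr^{1-q'}$. H\"older's inequality therefore gives
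\begin{equation}
I^*\leq C\e^{1-4/q}\Big(\int_s^{s+\e}\dx s'\int_{\R^2}|b(s',y)|^qe^{-|y|}\dx y\Big)^{2/q}.
\end{equation}
By Lemma~\ref{LemDrift}, $\big\langle\Id(t-s>\e)\sqrt{I^*}\big\rangle_u\leq CA\e^{1/2-2/q}$.

We now take $M=M(\e\eta)$ in (\ref{eqPsi1}) and $M=M(\eta)$ in (\ref{eqPsi2}), and apply Lemma~\ref{LemUI} to both. The lags $t-s\leq\e$ contribute at most $\e$. We obtain
\begin{equation}\label{eqUIfinal}
\big\langle\big(\psi-C_0\e^{-1}M(\e\eta)\big)_+\big\rangle_u\leq\e+C\eta+CA\,M(\eta)\,\e^{1/2-2/q}.
\end{equation}
Choose $\eta=A^{-35}$ and $\e=A^{-\kappa_0}$, where $\kappa_0(1/2-2/q)=214$. Then the right side of (\ref{eqUIfinal}) is at most $CA^{-35}\leq A^{-34}$. With $\kappa_1=6\kappa_0+179$ we have $C_0\e^{-1}M(\e\eta)\leq A^{\kappa_1}$. The condition $\ell\leq N/4$ holds in both applications of Lemma~\ref{LemUI}, because $u\leq N^2A^{-\kappa_1}$.
\end{proofOF}

\subsubsection*{Proof of the focusing estimate}
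We shall evaluate Gaussian fields at the position of the characteristic, which depends on the same noise. The following bound holds at all positions at once.

\begin{lem}\label{LemGauss}
Let $x\mapsto f_x$ be a smooth map from $\R^2$ to $L^2(\R_+\times\T)$ with $\|\partial_x^\beta f_x\|_2\leq R^{-|\beta|}$ for $|\beta|\leq2$. Then
\begin{equation}
|\xi(f_x)|+R\,|\nabla_x\xi(f_x)|\leq Y(1+|x|/R)\qquad\textrm{for all }x\in\R^2,
\end{equation}
where, for each $n$, $\E Y^n$ is bounded by a constant depending only on $n$.
\end{lem}
\begin{proof}
By scaling we can take $R=1$. For $n>2$ the Sobolev embedding $W^{2,n}\subset C^1$ bounds the $n$th moment of the supremum of the left side over a unit square. Now sum over the unit squares with the weights $(1+|x|)^{-n}$.
\end{proof}

\begin{proofOF}{Proposition~\ref{PropBias}}
Fix $j\geq2$ and set
\begin{equation}
u=u_j,\quad\tau=\tau_j,\quad R=A^5\sqrt\tau,\quad\Sigma=R^3/\sqrt\tau=A^{15}\tau,
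\end{equation}
and $k(r)=k_j(r)\Id(0\leq r\leq u/2)$. By (\ref{eqScales}), $\tau\geq1$ and $R\leq N/10$. Let $\Theta$ be an independent variable with density $\rho$, and $\hat X_r=X^{t,0}_r+\Theta$. By (\ref{eqMalliavin}), $D_{s,\cdot}h(t,0)$ is the density on $\T$ of $\hat X_{t-s}$ at fixed $\xi$. We write $\Ea$ for the expectation followed by the average over $t\in[0,S]$. Since $\sigma(u)\leq A\sqrt\tau$,
\begin{equation}\label{eqXhat}
\big(\Ea|\hat X_r|^p\big)^{1/p}\leq2A^{-4}R,\qquad r\leq u.
\end{equation}
Let $Y$ be as in Lemma~\ref{LemGauss}, possibly depending on $t$. As $p>4$, H\"older's inequality gives, for $r\leq u$,
\begin{equation}\label{eqTail}
\Ea\big[Y(1+|\hat X_r|/R)\,\Id(|\hat X_r|>R/2)\big]\leq C\,\Ea\big[Y(|\hat X_r|/R)^4\big]\leq CA^{-16}.
\end{equation}

\emph{The test function.} Let $\chi$ be a smooth function with values in $[0,1]$, equal to one on the unit disc and to zero outside the disc of radius two. Define on $\T$
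\begin{equation}
g_1(y)=(\ev\cdot y)\,\chi(y/R),\qquad g_2(y)=\tfrac12(\ev\cdot y)^2\chi(y/R).
\end{equation}
The Gaussian field
\begin{equation}
\zeta(s;x)=\Id(s\geq\tau)\,\xi\big(\tau^{-1}\Id_{(s-\tau,s)}\otimes g_2(\cdot-x)\big)
\end{equation}
measures how much the recent noise has bent the surface around $x$. Lemma~\ref{LemGauss} applies to $\zeta(s;\cdot)/(C\Sigma)$. Our test function is the adapted process $V(s)=\int\rho(x)\zeta(s;x)\dx x$. By (\ref{eqDuality}),
\begin{equation}\label{eqV}
\int V\tilde y_j\,\dx\mu=\int k(r)\,\Ea\,\zeta(t-r;\hat X_r)\,\dx r,
\end{equation}
and similarly for $\tilde y_{j-1}$. From Lemma~\ref{LemGauss} and (\ref{eqXhat}) we also get
\begin{equation}\label{eqV2}
\int V^2(\tilde y_j+\tilde y_{j-1})\,\dx\mu\leq C\Sigma^2.
\end{equation}

\emph{The faster average.} For $r\leq u_{j-1}$ we have $(\Ea|\hat X_r|^p)^{1/p}\leq2A\sqrt{\tau_{j-1}}\leq2A^{-37}R$. Since $\E\zeta(s;0)=0$, the gradient bound of Lemma~\ref{LemGauss} gives
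\begin{equation}\label{eqFast}
\Big|\int V\tilde y_{j-1}\,\dx\mu\Big|\leq C\Sigma A^{-37}\leq C\tau/A.
\end{equation}

\emph{The slower average.} Fix $t$, let $F=h(t,0)$ and
\begin{equation}
\omega(s_1,s_2)=\tau^{-1}\Id(0\leq s_2-\tau<s_1<s_2)\,k(t-s_2).
\end{equation}
For a bounded function $\phi(x_1,x_2)$ on $\T\times\T$, consider the two sides of (\ref{eqSym}) with $\Phi=\omega(s_1,s_2)\phi(x_1,x_2)$. Let $\B(\phi)$ be their common value, averaged over $t\in[0,S]$. In the left form, $x_2$ is set equal to $\hat X_{t-s_2}$ and $(s_1,x_1)$ is integrated against the noise. In the right form the roles are exchanged. All lags which occur are at most $u/2+\tau\leq u$. By the left form, (\ref{eqV}) equals $\B\big(g_2(x_1-x_2)\big)$.

Let $\iota(x)=\Id(|x|\leq R/2)$ on $\T$. We decompose
\begin{equation}\label{eqDecomp}
g_2(x_1-x_2)=-g_1(x_1)g_1(x_2)\iota(x_2)+g_2(x_1)+g_2(x_2)\iota(x_2)+\phi'+\phi'',
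\end{equation}
where
\begin{align}
\phi'&=(1-\iota(x_2))\big[g_2(x_1-x_2)-g_2(x_1)\big],\\
\phi''&=\iota(x_2)\big[g_2(x_1-x_2)-g_2(x_1)-g_2(x_2)+g_1(x_1)g_1(x_2)\big].
\end{align}
We treat the terms of (\ref{eqDecomp}) in turn.

1) We have $\int_\T D_{s,y}F\,\dx y=1$ for $0<s<t$, and the noise has mean zero. So $\B(\phi)=0$ if $\phi$ depends only on $x_1$, by the left form, or only on $x_2$, by the right form. The second and third terms drop out.

2) The function $\phi'$ vanishes unless $|x_2|>R/2$. We use the left form. Lemma~\ref{LemGauss} applies to $\tau^{-1}\Id_{(s_2-\tau,s_2)}\otimes[g_2(\cdot-x)-g_2]$ divided by $C\Sigma$. By (\ref{eqTail}), $|\B(\phi')|\leq C\Sigma A^{-16}$.

3) The function $\phi''$ vanishes unless $|x_1|>R/2$, because $g_1$ is linear and $g_2$ is quadratic on the disc of radius $R$. We use the right form. For $|\beta|\leq2$ we have $\|\partial_{x_1}^\beta\phi''(x_1,\cdot)\|_2\leq CR^{3-|\beta|}$. By (\ref{eqk}), $\|\omega(s_1,\cdot)\|_2\leq C\tau^{-3/2}e^{-(t-s_1)/\tau}$. We apply Lemma~\ref{LemGauss} and (\ref{eqTail}) at each lag $t-s_1$ and integrate over it. This gives $|\B(\phi'')|\leq C\Sigma A^{-16}$.

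4) For the first term we use the left form. With
\begin{equation}
f_{t,r}=\Id(t\geq r+\tau)\,\tau^{-1}\Id_{(t-r-\tau,t-r)}\otimes g_1
\end{equation}
it contributes $-\int k(r)\,\Ea[\xi(f_{t,r})(g_1\iota)(\hat X_r)]\dx r$. The periodic function $g_1\iota$ differs from $x\mapsto\ev\cdot x$ by at most $2|x|\Id(|x|>R/2)$ on $\R^2$, and $\|f_{t,r}\|_2\leq C\Sigma/R$. By (\ref{eqTail}) we can replace $(g_1\iota)(\hat X_r)$ by $\ev\cdot\hat X_r$ with an error $\Or(\Sigma A^{-16})$. Now $\xi(f_{t,r})$ is $\F_{t-r}$-measurable. For $t\geq r+\tau$, Lemma~\ref{LemGalilei}, (\ref{eqIBP}) and translation invariance give
\begin{align}
\E\big[\xi(f_{t,r})\,\ev\cdot\hat X_r\big]&=\lambda r\;\ev\cdot\nabla_x\E\big[\xi(f_{t,r})h(t,x)\big]\Big|_{x=0}\nonumber\\
&=\frac{\lambda r}{\tau}\int_r^{r+\tau}\E\big[\ev\cdot\nabla g_1(\hat X_{r'})\big]\dx r'.
\end{align}
The function $\ev\cdot\nabla g_1$ is bounded by $C$ and equals one on the disc of radius $R$. By (\ref{eqXhat}), replacing it by one costs $\Or(\tau A^{-16})$ in total.

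Since $\Sigma A^{-16}=\tau/A$, we have shown that
\begin{equation}\label{eqSlow}
\int V\tilde y_j\,\dx\mu=-\lambda\int r\,k(r)\Big(1-\frac{r+\tau}S\Big)\dx r+\Or(\tau/A).
\end{equation}
On the support of $k$ we have $r+\tau\leq S/2$. By (\ref{eqk}), the last integral is at least $\tau/4$ for large $A$.

\emph{Conclusion.} By (\ref{eqFast}), (\ref{eqSlow}), the Cauchy-Schwarz inequality and (\ref{eqV2}),
\begin{equation}
\frac{|\lambda|\tau}5\leq\Big|\int V(\tilde y_j-\tilde y_{j-1})\,\dx\mu\Big|\leq C\Sigma\,\mathrm{Hel}(\tilde y_j,\tilde y_{j-1}).
\end{equation}
Thus $\mathrm{Hel}(\tilde y_j,\tilde y_{j-1})\geq A^{-15}/C$. By (\ref{eqTrunc}), $\mathrm{Hel}(y_i,\tilde y_i)\leq2e^{-A/4}$ for all $i\geq1$, and the claim follows.
\end{proofOF}

The last step shows why dimension two is critical. In dimension $d$ one has $\Sigma=R^{2+d/2}/\sqrt\tau$, so that $\tau/\Sigma$ is proportional to $\tau^{(2-d)/4}$. For $d\geq3$ the resulting lower bounds are summable over the scales and give no contradiction.

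\appendix
\section{The solution and its derivatives}\label{AppSolutions}
Here $N$ and the time horizon are fixed, and constants may depend on them. Let $Z$ solve (\ref{eqKPZ}) with $Q=0$. It is a Gaussian process, continuous in time with values in $C^n(\T)$ for every $n$. The function $v=h-Z$ has to solve
\begin{equation}\label{eqv}
\partial_tv=\tfrac12\Delta v+\tfrac12\nabla(v+Z)\cdot Q\nabla(v+Z).
\end{equation}
The usual contraction argument gives a unique local solution. It is smooth in space, $C^1$ in time, depends continuously on $Z$, and extends as long as $\nabla v$ stays bounded. Differentiating (\ref{eqv}) we get
\begin{equation}\label{eqGradv}
\partial_t\nabla v=\tfrac12\Delta\nabla v+(b\cdot\nabla)\nabla v+(\nabla^2Z)\,b,\qquad b=Q\nabla(v+Z).
\end{equation}
By the maximum principle,
\begin{equation}
\|\nabla v(t)\|_\infty\leq C\int_0^t\|\nabla^2Z(s)\|_\infty\big(\|\nabla v(s)\|_\infty+\|\nabla Z(s)\|_\infty\big)\dx s.
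\end{equation}
Gronwall's lemma gives $\|\nabla h(t)\|_\infty\leq C\exp(C\sup_{s\leq t}\|Z(s)\|_{C^2})$. Hence the solution is global. By Fernique's theorem, the supremum of $|h|+|\nabla h|$ over a bounded time interval has all moments. The same argument applies to $H^\alpha$ of Lemma~\ref{LemGalilei}.

\begin{proofOF}{Lemma~\ref{LemResponse}}
Let $f\in L^2(\R_+\times\T)$ and let $h^\e$ be the solution driven by $\xi+\e f$. The quotient $w=(h^\e-h)/\e$ solves the linear equation
\begin{equation}
\partial_tw=\tfrac12\Delta w+\tfrac12Q(\nabla h^\e+\nabla h)\cdot\nabla w+\rho*f,\qquad w(0,\cdot)=0.
\end{equation}
By the maximum principle, $|w(t,x)|\leq\sqrt t\,\|\rho\|_2\|f\|_2$. As $\e\to0$ the drift converges uniformly to $b$, so $w(t,x)\to\Eq\int_0^t(\rho*f)(s,X^{t,x}_{t-s})\,\dx s$. A square integrable functional which is Lipschitz along the Cameron-Martin space lies in $\mathbb{D}^{1,2}$, and its Malliavin derivative is given by its directional derivatives~\cite{ES93}.
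\end{proofOF}

In the same way $w=H^\alpha-h$ solves $\partial_tw=\frac12\Delta w+b^\alpha\cdot(\nabla w+\alpha)$, with $b^\alpha=\frac12Q(\nabla H^\alpha+\alpha+\nabla h)$. This identifies the derivative at $\alpha=0$. By (\ref{eqShear}), the law of $\sup|\nabla H^\alpha|$ does not depend on $\alpha$. So the quotients $w/|\alpha|$, $|\alpha|\leq1$, are bounded in $L^2(\Pb)$, and one can differentiate under the expectation in the proof of Lemma~\ref{LemGalilei}.

\section{Moments of the drift}\label{AppDrift}
The velocity of a characteristic is a martingale up to terms coming from the noise. A large drift therefore forces a large displacement in unit time.

\begin{proofOF}{Lemma~\ref{LemDrift}}
Fix $t$ and write $X=X^{t,0}$. Let $Z$ now solve the linear equation started from zero at time $\max\{t-1,0\}$, with $Z=0$ before. Then $v=h-Z$ satisfies (\ref{eqGradv}) on $[t-1,t]$. For $0\leq r\leq1$ define
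\begin{equation}
U_r=Q\nabla v,\quad a_r=Q\nabla Z,\quad\Gamma_r=Q\nabla^2Z,\quad\Xi_r=1+|\nabla Z|+|\nabla^2Z|,
\end{equation}
all evaluated at $(t-r,X_r)$. The drift of $X$ is $U_r+a_r$. At fixed $\xi$, It\^o's formula and (\ref{eqGradv}) show that $U_r+\int_0^r\Gamma(U+a)\,\dx r'$ is a martingale. Let the matrix $L_r$ solve $\dot L=L\Gamma$, with $L_0$ the identity. Then $L_rU_r+\int_0^rL\Gamma a\,\dx r'$ is a martingale too. Averaging over $r$ we get
\begin{equation}
U_0=\Eq\int_0^1\Big(L_rU_r+\int_0^rL\Gamma a\,\dx r'\Big)\dx r.
\end{equation}
We substitute $U_r\dx r=\dx X_r-\dx B_r-a_r\dx r$. The Brownian integral has mean zero, and $\int_0^1L\,\dx X=L_1X_1-\int_0^1L\Gamma X\,\dx r$. Since $|L_r|\leq C\exp(C\int_0^1\Xi)$,
\begin{equation}\label{eqDrift}
|b(t,0)|\leq C\,\Xi_0+C\,\Eq\Big[e^{C\int_0^1\Xi_r\dx r}\Big(|X_1|+\int_0^1\Xi_r^2(1+|X_r|)\,\dx r\Big)\Big].
\end{equation}

The supremum of $|\nabla Z|+|\nabla^2Z|$ over $[t-1,t]$ and a unit square has Gaussian tails, uniformly in $t$ and $N$. Summing over the unit squares as in Lemma~\ref{LemGauss}, we find for each $n$ that $e^{n\Xi_r}\leq Y_n(1+|X_r|)$, where $Y_n$ has all moments bounded uniformly in $t$ and $N$. Hence $\Ea\,e^{n\Xi_r}\leq C_n(1+\sigma(1))$. We insert this into (\ref{eqDrift}) and use the inequalities of Jensen and H\"older, together with $q<p$. The result is $(\Ea|b(t,0)|^q)^{1/q}\leq C(1+\sigma(1))^2\leq CA$.
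\end{proofOF}

\begin{thebibliography}{99}

\bibitem{ACH24}
A.~Aggarwal, I.~Corwin, and M.~Hegde, \emph{KPZ fixed point convergence of the ASEP and stochastic six-vertex models}, arXiv:2412.18117.

\bibitem{AR15}
J.~Avigad and J.~Rute, \emph{Oscillation and the mean ergodic theorem for uniformly convex Banach spaces}, Ergodic Theory Dynam. Systems \textbf{35} (2015); arXiv:1203.4124.

\bibitem{BK18}
Y.~Bakhtin and K.~Khanin, \emph{On global solutions of the random Hamilton-Jacobi equations and the KPZ problem}, Nonlinearity \textbf{31} (2018), R93--R121.

\bibitem{Crit26}
Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie, and N.~Zygouras, \emph{The Critical 2D KPZ Process}, arXiv:2610.31614.

\bibitem{BF14}
A.~Borodin and P.L.~Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. \textbf{325} (2014), 603--684.

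\bibitem{BFP07}
A.~Borodin, P.L.~Ferrari, and M.~Pr\"ahofer, \emph{Fluctuations in the discrete TASEP with periodic initial configurations and the Airy$_1$ process}, Int. Math. Res. Papers (2007); arXiv:math-ph/0611071.

\bibitem{CET23}
G.~Cannizzaro, D.~Erhard, and F.~Toninelli, \emph{The stationary AKPZ equation: logarithmic superdiffusivity}, Comm. Pure Appl. Math. \textbf{76} (2023); arXiv:2007.12203.

\bibitem{CET23b}
G.~Cannizzaro, D.~Erhard, and F.~Toninelli, \emph{Weak coupling limit of the anisotropic KPZ equation}, Duke Math. J. \textbf{172} (2023).

\bibitem{CKM26}
G.~Cannizzaro, T.~Klose, and Q.~Moulard, \emph{Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension}, arXiv:2601.05945.

\bibitem{CSZ20}
F.~Caravenna, R.~Sun, and N.~Zygouras, \emph{The two-dimensional KPZ equation in the entire subcritical regime}, Ann. Probab. \textbf{48} (2020), 1086--1127.

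\bibitem{CH02}
P.~Carmona and Y.~Hu, \emph{On the partition function of a directed polymer in a Gaussian random environment}, Probab. Theory Related Fields \textbf{124} (2002), 431--457.

\bibitem{Cha13}
S.~Chatterjee, \emph{The universal relation between scaling exponents in first-passage percolation}, Ann. of Math. \textbf{177} (2013), 663--697.

\bibitem{CY06}
F.~Comets and N.~Yoshida, \emph{Directed polymers in random environment are diffusive at weak disorder}, Ann. Probab. \textbf{34} (2006), 1746--1770.

\bibitem{ES93}
O.~Enchev and D.W.~Stroock, \emph{Rademacher's theorem for Wiener functionals}, Ann. Probab. \textbf{21} (1993), 25--33.

\bibitem{Eva10}
L.C.~Evans, \emph{Adjoint and compensated compactness methods for Hamilton-Jacobi PDE}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 1053--1088.

\bibitem{KPZ86}
M.~Kardar, G.~Parisi, and Y.-C.~Zhang, \emph{Dynamic scaling of growing interfaces}, Phys. Rev. Lett. \textbf{56} (1986), 889--892.

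\bibitem{Kre85}
U.~Krengel, \emph{Ergodic Theorems}, de Gruyter, Berlin, 1985.

\bibitem{Lac10}
H.~Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. \textbf{294} (2010), 471--503.

\bibitem{LQSY04}
C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T.~Yau, \emph{Superdiffusivity of asymmetric exclusion process in dimensions one and two}, Comm. Math. Phys. \textbf{244} (2004), 455--481.

\bibitem{MQR21}
K.~Matetski, J.~Quastel, and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021), 115--203.

\bibitem{Mou26}
Q.~Moulard, \emph{Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, arXiv:2610.18847.

\bibitem{Nua06}
D.~Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, Berlin, 2006.

\bibitem{PS97}
M.~Pr\"ahofer and H.~Spohn, \emph{An exactly solved model of three-dimensional surface growth in the anisotropic KPZ regime}, J. Stat. Phys. \textbf{88} (1997), 999--1012.

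\bibitem{Sas05}
T.~Sasamoto, \emph{Spatial correlations of the 1D KPZ surface on a flat substrate}, J. Phys. A \textbf{38} (2005), L549--L556.

\bibitem{Wol91}
D.E.~Wolf, \emph{Kinetic roughening of vicinal surfaces}, Phys. Rev. Lett. \textbf{67} (1991), 1783--1786.

\bibitem{Yau04}
H.-T.~Yau, \emph{$(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process}, Ann. of Math. \textbf{159} (2004), 377--405.

\bibitem{Asym26}
\emph{Universality of the critical two-dimensional KPZ field for asymmetric growth equations}, preprint, arXiv:2612.44432.

\end{thebibliography}

\end{document}
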